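# Global regularity for the De Gregorio equation on the circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth solution of the De Gregorio equation on the circle exists for all time. No assumption is made on the sign, symmetry, size, mean or zero set of the data. More generally, the periodic equation $\omega_t+au\omega_x=u_x\omega$, $u_x=H\omega$, has global solutions in $H^s$, $s\ge2$, for every $a\ge1$. This range of $a$ is sharp. The proof uses a pointwise energy resembling the $\dot H^{1/2}$ entropy production exploited by Bae and Granero-Belinchón. It gives a one-sided bound on the second derivative of $\log u_x$, and from it a universal distortion bound for the flow.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, and let $H$ be the Hilbert transform, $He^{inx}=-i\,\mathrm{sgn}(n)e^{inx}$. We study

$$
\omega_t+a\,u\,\omega_x=u_x\,\omega,\qquad u_x=H\omega,\qquad \int_{\mathbb T}u\,dx=0. \tag{1.1}
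$$

The other usual normalization, $u(0,t)=0$, differs from this one by a time-dependent translation.

The case $a=0$ is the Constantin–Lax–Majda model of vortex stretching [CLM]. The case $a=1$ is De Gregorio's model of the three-dimensional Euler equations [DG]. The family was introduced by Okamoto, Sakajo and Wunsch [OSW]. It has been conjectured that smooth periodic solutions of De Gregorio's equation never blow up; see [OSW, EJ, LSS] and the account in [C2].

### Previous results

For $a\ge 1$, global regularity on the circle was known for special classes of data.

* Jia, Stewart and Šverák [JSS] treated $a=1$ and data close to an equilibrium $A\sin(x-x_0)$. Chen [C1] treated $a$ slightly above $1$ and data close to such an equilibrium.
* Lei, Liu and Ren [LLR] treated $a=1$ and data of one sign with $|\omega_0|^{1/2}\in H^1$.
* Chen [C2] treated $a=1$ and odd data of one sign on a half period, with $\omega_0/x$ bounded, under a weighted condition on $\omega_0'$.
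* Hou, Qin and Song [HQS1] recently treated odd data that are nonpositive on $(0,\pi)$. Their theorem covers every $a\ge1$ for smooth data in this class with $H\omega_0\le0$ at the zeros in $(0,\pi)$.

Blow-up is known in the following cases.

* For every $0<a<1$, the periodic solution with $\omega_0=-\sin x$ blows up [HQS1, Theorem 1.1]. Blow-up for $a<1$ close to $1$ was proved earlier in [C1].
* For $a=1$, there is blow-up on the circle from data in $C^\alpha\cap H^s$, for any $\alpha<1$ and $s<3/2$ [C2].
* On the real line, smooth compactly supported data can blow up for $a=1$ [CHH] and for $a$ slightly below $3/2$ [HQS2].

### The new result

**Theorem 1.** *Let $a\ge1$ and $s\ge2$. For every real $\omega_0\in H^s(\mathbb T)$, equation (1.1) has a unique global solution $\omega\in C([0,\infty);H^s(\mathbb T))$. In particular, every smooth solution of the De Gregorio equation on the circle stays smooth for all time.*

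**Corollary 2.** *Let $a\in\mathbb R$. All smooth solutions of (1.1) are global if and only if $a\ge1$.*

The proof does not give a growth rate for the norms, and it does not cover $3/2\le s<2$.

### The method and its sources

Bae and Granero-Belinchón [BG] construct weak solutions of other transport equations with nonlocal velocity. Their key observation is that the nonlinearity hides a positive $\dot H^{1/2}$ energy, which appears when one differentiates a logarithmic quantity. For $\theta_t+(\theta H\theta)_x=0$, the identity is
$$\frac{d}{dt}\int\theta\log\theta\,dx=-\|\theta\|_{\dot H^{1/2}}^2.$$
They then use Cotlar's identity to find a sign at higher order as well.

A similar structure appears here along single trajectories, for the logarithm of the strain $\sigma=u_x$. The production term is the $\dot H^{1/2}$ energy $E$ of the difference quotient of $u$.

The identity containing $E$, namely (2.2) below, is essentially known. See Silvestre and Vicol [SV, §3] on the line, and Bauer, Kolev and Preston [BKP] on the circle. Its interpretation as a force of fixed sign along trajectories appears in [BKP, P], and this sign is also used in [HQS1].

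The new step is to go two derivatives higher, using (2.3). Where the strain dominates the vorticity, this forces $\log\sigma$ to be almost concave. We deduce that the Jacobian of the flow on such an interval is at most a constant times its average. This is analogous to the Koebe distortion principle in one-dimensional dynamics. Near a zero of $\omega$ it gives $|\omega|\lesssim$ distance to the zero, and on the circle that distance is bounded.

## 2. Pointwise identities

### Local theory

We use the following standard facts; see [OSW] and [HQS1, §3]. For $\omega_0\in H^s$, $s\ge2$, there is a unique maximal solution
$$\omega\in C([0,T);H^s)\cap C^1([0,T);H^{s-1}).$$
Its mean $m$ is constant, and

$$
T<\infty\quad\Longrightarrow\quad \sup_{t<T}\|\omega(t)\|_\infty=\infty. \tag{2.1}
$$

Indeed, higher regularity persists while the $H^1$ norm is bounded, and
$$\frac d{dt}\|\omega\|_{H^1}\le C(\|\omega\|_\infty+\|H\omega\|_\infty)\|\omega\|_{H^1},\qquad \|H\omega\|_\infty\le C(1+\|\omega\|_\infty)\log(e+\|\omega\|_{H^1}).$$

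### The two energies

We regard all functions as periodic functions on $\mathbb R$. A prime denotes $\partial_x$, and
$$
D_t=\partial_t+au\partial_x,\qquad \sigma=u_x=H\omega,\qquad z=\sigma+i\omega .
$$
At a fixed time, write
$$
\omega-m+i\sigma=\sum_{n\ge1}nf_ne^{inx},\qquad u=-\operatorname{Re}\sum_{n\ge1}f_ne^{inx}.
$$
Since $\omega\in H^2$, we have $\sum n^2|f_n|<\infty$. For $\tau>0$, put
$$
\alpha_\tau=\sum_{n>\tau}f_ne^{inx},\qquad \beta_\tau=\sum_{n>\tau}(n-\tau)f_ne^{inx},
$$
and define the nonnegative functions
$$
E(x)=\int_0^\infty\tau|\alpha_\tau(x)|^2\,d\tau,\qquad F(x)=\int_0^\infty\tau|\beta_\tau(x)|^2\,d\tau .
$$
Up to a constant factor, $E(x)$ is the squared $\dot H^{1/2}(\mathbb R)$ seminorm of $r\mapsto (u(x+r)-u(x))/r$.

**Lemma 2.1.** *The function $E$ is $C^2$ in $x$. For every real $a$,*

$$
D_tz=\tfrac12(z^2+m^2)-aE. \tag{2.2}
$$

*Moreover,*

$$
E''=6F-\tfrac12|z'|^2,\qquad |E'|\le2\sqrt{EF}. \tag{2.3}
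$$

*Proof.* Expand each quadratic expression in the terms $f_n\bar f_l\,e^{i(n-l)x}$, and let $p=\min(n,l)$, $q=\max(n,l)$. The coefficients of $E$, $F$ and $|z'|^2$ are, respectively,
$$
\frac{p^2}{2},\qquad \int_0^p\tau(p-\tau)(q-\tau)\,d\tau=\frac{p^3q}{6}-\frac{p^4}{12},\qquad p^2q^2 .
$$
The coefficient of $E''$ is
$$-\tfrac12p^2(q-p)^2=p^3q-\tfrac12p^4-\tfrac12p^2q^2.$$
All these series converge absolutely. This proves that $E\in C^2$ and gives the identity in (2.3).

Next, $\alpha_\tau'=i(\beta_\tau+\tau\alpha_\tau)$, so
$$E'=2\int_0^\infty\tau\operatorname{Re}(i\bar\alpha_\tau\beta_\tau)\,d\tau.$$
The Cauchy–Schwarz inequality gives the inequality in (2.3).

The imaginary part of (2.2) is (1.1). For the real part, write
$$
D_t\sigma=H(\sigma\omega)+a\big(uH\omega'-H(u\omega')\big).
$$
The function $(\omega-m+i\sigma)^2$ has only positive frequencies. This gives Cotlar's identity
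$$H(\sigma\omega)=\tfrac12(\sigma^2-\omega^2+m^2).$$

In the commutator $uH\omega'-H(u\omega')$, only frequencies of opposite signs interact. The mode $-\frac12f_ne^{inx}$ of $u$ and the mode $-\frac i2l^2\bar f_le^{-ilx}$ of $\omega'$ contribute the coefficient $-\frac14l^2(1+\mathrm{sgn}(n-l))$. The conjugate interactions contribute $-\frac14n^2(1+\mathrm{sgn}(l-n))$. The sum is $-p^2/2$, so the commutator equals $-E$. ∎

The energy $E$ also controls how averages of the strain change with scale. Fix $\varphi\in C_c^\infty((\frac12,1))$ with $\varphi\ge0$ and $\int\varphi=1$. For $r\ne0$, set
$$
Q_r(x)=\int\varphi(v)\,\sigma(x+rv)\,dv .
$$

**Lemma 2.2.** *If $r_1$ and $r_2$ have the same sign, then, with an absolute constant $C$,*
$$
|Q_{r_1}(x)-Q_{r_2}(x)|^2\le C\,E(x)\big(1+|\log(r_1/r_2)|\big).
$$

*Proof.* Let $\hat\varphi(\xi)=\int\varphi(v)e^{i\xi v}dv$ and $\psi=\frac{d}{d\xi}(\xi\hat\varphi)$. The function $\psi$ is Schwartz. Since $n\hat\varphi(nr)=\int_0^n\psi(\tau r)\,d\tau$,
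$$
Q_r=\operatorname{Im}\int_0^\infty\psi(\tau r)\,\alpha_\tau\,d\tau .
$$
Splitting the integral at $1/|r_1|$ and $1/|r_2|$ gives
$$\int_0^\infty|\psi(\tau r_1)-\psi(\tau r_2)|^2\,\frac{d\tau}\tau\le C(1+|\log(r_1/r_2)|).$$
Now apply the Cauchy–Schwarz inequality. ∎

### Derivatives along the flow

From now on $a\ge1$. Fix $t_0\in[0,T)$. Let $X(y,t)$ be the flow of $au$, with $X(y,t_0)=y$. We identify functions of $(x,t)$ with functions of the label and time $(y,t)$ through $x=X(y,t)$. A prime always denotes the derivative in $x$. Put
$$
V=\exp\int_{t_0}^t\sigma\,dt,\qquad J=\partial_yX=V^a,\qquad W=V^{2a-1}.
$$
Here and below, time integrals are taken along a trajectory. Thus
$$\omega=V\,\omega(y,t_0),\qquad VW=J^2.$$

Differentiating (2.2) once gives

$$
D_t(\sigma')=(1-a)\sigma\sigma'-\omega\omega'-aE',\qquad D_t(\omega')=(1-a)\sigma\omega'+\omega\sigma'. \tag{2.4}
$$

Differentiating again gives
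$$D_t(z'')=(z-2a\sigma)z''+(z')^2-a\sigma'z'-aE''.$$
Use (2.3) and the identity $\frac12|z'|^2-\sigma'z'=-\frac12(z')^2$. Then $Z=Wz''$ satisfies

$$
D_tZ=i\omega Z+W\Big[\big(1-\tfrac a2\big)(z')^2-6aF\Big]. \tag{2.5}
$$

These computations are classical for smooth solutions. For $H^2$ solutions, integrate (2.2) along trajectories. The result is an identity in $H^2$ in the variable $y$, which can be differentiated twice. Hence (2.4) holds on every trajectory and (2.5) holds on almost every trajectory. Inequalities below that involve $z''$ hold, at each time, almost everywhere in space. We only use them after integration in space.

## 3. Almost concavity of the logarithm of the strain

We use two small parameters, $0<\delta\le\frac1{10}$ and $0<\varepsilon\le\frac12$. We will fix $\delta=\delta(a)$ in Lemma 4.2. The parameter $\varepsilon$ is always sufficiently small in terms of $a$ and $\delta$. Until $\delta$ is fixed, **the constants $c,C,C_j$ depend only on $a$, and not on $\delta$ or $\varepsilon$.**

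**Definition.** Let $t_0\le t_1<T$ with $t_1-t_0\le1$. A nondegenerate compact interval $I$ of labels is *admissible on $[t_0,t_1]$* if, for some $N\ge1$, the following three conditions hold.

1. $|\omega'(y,t_0)|\le N$ for $y\in I$.
2. $|\omega|+|m|+N^2\le\varepsilon\sigma$ on $I\times[t_0,t_1]$.
3. $\int_Ih_0\,dy\le\varepsilon$, where $h_0=\big(1+(\sigma')^2/\sigma+|z''|\big)\big|_{t=t_0}$.

Write $I_t=X(I,t)$. Our main estimate is the following.

**Proposition 3.1 (bounded distortion).** *There are $\varepsilon>0$ and $C_\sharp\ge1$, depending only on $a$, such that every interval admissible on $[t_0,t_1]$ satisfies*
$$
\max_{y\in I}J(y,t_1)\le C_\sharp\,\frac{|I_{t_1}|}{|I|}.
$$

The proof occupies Sections 3–5. Throughout, $I$ is admissible and $t\in[t_0,t_1]$.

On $I$ we have $\sigma\ge1$ and $V\ge1$. Since $|I|\le\varepsilon$, periodicity gives $|I_t|\le2\pi$. By (2.2), $D_t\sigma\le\frac34\sigma^2-E$. This yields the pointwise entropy inequality

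$$
D_t\log\frac V\sigma\ge\frac\sigma4+\frac E\sigma. \tag{3.1}
$$

In particular, $D_t(V/\sigma)\ge V/4$. Therefore

$$
\int_{t_0}^tV\,dt\le\frac{4V}\sigma,\qquad \int_{t_0}^t|\omega|\,dt\le\frac{4|\omega|}\sigma\le4\varepsilon. \tag{3.2}
$$

Errors will be measured by
$$
h=h_0+\frac{N^2V}{\sigma},\qquad g=\frac hW .
$$
They are small in the following sense:

$$
\int_{I_t}g\,dx=\int_Ih_0V^{1-a}\,dy+\int_{I_t}\frac{N^2V^{2-2a}}\sigma\,dx\le\varepsilon+2\pi\varepsilon\le8\varepsilon. \tag{3.3}
$$

Finally, define
$$
\mu=\frac{\sigma'}\sigma,\qquad A=W\sigma\mu^2,
$$
$$
R=W\big(|z'|^2+F+\mu^2E\big),\qquad S=W\big(\delta(\sigma')^2+(\omega')^2+F+\mu^2E\big),
$$
$$
Y=1+A|_{t=t_0}+\int_{t_0}^tR\,dt .
$$
The function $Y$ is nondecreasing in time. Since $\delta R\le S$,

$$
Y\le h+\delta^{-1}\int_{t_0}^tS\,dt. \tag{3.4}
$$

**Lemma 3.2.** *We have $A\le CY$, and*

$$
W\sigma\,(\delta\mu^2-\mu')\ \ge\ \frac1{20}\int_{t_0}^tS\,dt-C_1h. \tag{3.5}
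$$

*Proof.* **Step 1: the derivative of the vorticity.** By (2.4),
$$D_t(V^{a-1}\omega')=\omega V^{a-1}\sigma'.$$
By (3.2), $\int_{t_0}^t\omega^2V^{-1}dt\le4\varepsilon|\omega(y,t_0)|$. Also $\int_{t_0}^t W(\sigma')^2dt\le Y$. The Cauchy–Schwarz inequality therefore gives
$$
W(\omega')^2=V(V^{a-1}\omega')^2\le V\big(2N^2+8\varepsilon|\omega(y,t_0)|\,Y\big).
$$
Integrate in time, using (3.2) and the monotonicity of $Y$:

$$
\int_{t_0}^tW(\omega')^2\,dt\le8h+32\varepsilon^2Y. \tag{3.6}
$$

**Step 2: rough bounds.** By (2.2) and (2.4),

$$
D_tA=W\Big[\tfrac12(\sigma')^2+a(\mu^2E-2\mu E')+\tfrac12\mu^2(\omega^2-m^2)-2\mu\omega\omega'\Big]. \tag{3.7}
$$

We have $|\mu|(|\omega|+|m|)\le\varepsilon|\sigma'|$ by admissibility, and $|\mu E'|\le\mu^2E+F$ by (2.3). Hence $|D_tA|\le CR$, so $A\le CY$.

The term $i\omega Z$ in (2.5) does not change $|Z|$. Thus $|Z|\le h_0+CY$, and (3.2) gives

$$
\int_{t_0}^t|\omega||Z|\,dt\le4\varepsilon(h_0+CY). \tag{3.8}
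$$

**Step 3: the sign.** Let $\lambda=1+\delta$ and $P=\lambda A-\operatorname{Re}Z$. Since $\sigma''/\sigma=\mu'+\mu^2$, the function $P$ is the left side of (3.5). By (2.5) and (3.7),
$$
\begin{aligned}
D_tP={}&W\Big[\frac{\lambda+a-2}2(\sigma')^2+a\big(6F-2\lambda\mu E'+\lambda\mu^2E\big)\Big]\\
&+W\Big[\big(1-\tfrac a2\big)(\omega')^2+\tfrac\lambda2\mu^2(\omega^2-m^2)-2\lambda\mu\omega\omega'\Big]+\omega\operatorname{Im}Z .
\end{aligned}
$$
Here $\lambda+a-2\ge\delta$. By (2.3),
$$
2\lambda|\mu E'|\le4\lambda|\mu|\sqrt{EF}\le5F+\tfrac45\lambda^2\mu^2E .
$$
Moreover, $\lambda-\frac45\lambda^2\ge\frac1{10}$ for $1\le\lambda\le\frac{11}{10}$. Consequently
$$
D_tP\ge\tfrac1{10}S-CW(\omega')^2-C\varepsilon R-|\omega||Z| .
$$
Initially $P\ge-h_0$. Integrating and using (3.6) and (3.8), we get
$$
P\ge\tfrac1{10}\int_{t_0}^tS\,dt-Ch-C\varepsilon Y .
$$
By (3.4), this implies (3.5) once $C\varepsilon\le\delta/20$. ∎

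## 4. The shape of the strain

Set $\eta=10^{-3}/a$. By (3.3), (3.5) and $\sigma\ge1$, for small $\varepsilon$ we have on $I_t$

$$
\mu'\le\delta\mu^2+C_1g,\qquad \sigma''\le(1+\delta)\mu\sigma'+C_1g,\qquad \int_{I_t}C_1g\,dx\le\eta. \tag{4.1}
$$

The reflection $\omega(x)\mapsto-\omega(-x)$ preserves (1.1) and admissibility, and it sends $\sigma(x)$ to $\sigma(-x)$. Every estimate below therefore has a mirror image.

Let $d_-(x)$ and $d_+(x)$ be the distances from $x$ to the left and right endpoints of $I_t$.

**Lemma 4.1.** *At a fixed time, the following statements hold for points of $I_t$.*

**(a)** *Let $0<r\le2\pi$ and $x\le\tilde x\le x+r$. If $\mu(\tilde x)\ge2/r$, then $\mu(x)\ge1/r$.*

**(b)** *If $x_1\le x\le x_2$, then $\min\{\sigma(x_1),\sigma(x_2)\}\le e^2\sigma(x)$.*

**(c)** *If $|\tilde x-x|\,|\mu(x)|<1$, then*
$$\sigma(\tilde x)\le e^2\sigma(x),\qquad \sigma(\tilde x)-\sigma(x)\le10\big(|\sigma'(x)|+\eta\big)|\tilde x-x|.$$

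**(d)** *If $\mu(x)d_-(x)\ge8$, then $\sigma$ is increasing on $I_t\cap(-\infty,x]$, and $E(x)\ge c\,\sigma(x)^2$.*

*Proof.* (a) Otherwise, on some subinterval of $[x,\tilde x]$, the function $\mu$ rises from $1/r$ to $2/r$ while staying between these values. By (4.1), its increase there is at most $4\delta/r+\eta<1/r$. This is a contradiction.

(b) Apply (a) with $r=2\pi$. If $\mu\ge1/\pi$ somewhere in $[x,x_2]$, then $\mu>0$ on $[x_1,x]$, so $\sigma(x_1)\le\sigma(x)$. Otherwise $\sigma(x_2)\le e^2\sigma(x)$.

(c) By reflection, assume $r=\tilde x-x>0$. By (a), $\mu<2/r$ on $[x,\tilde x]$. This gives the first inequality. By (4.1), the function $p=\max(\sigma',0)$ satisfies
$$p'\le(2.2/r)\,p+C_1g$$
on this interval. Since $e^{2.2}<10$, Gronwall's inequality gives $p\le10(|\sigma'(x)|+\eta)$. Integrating gives the second inequality.

(d) Write $d=d_-(x)$. Part (a) with $r=d$ shows that $\mu>0$ to the left of $x$. Part (a) with $r=2/\mu(x)\le d/4$ gives $\sigma(x-r)\le\sigma(x)/e$. Hence there is $0<w\le d/4$ with
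$$\sigma(x-w)=\tfrac12\sigma(x).$$

At some point of $(x-w,x)$ we have $\mu=(\log2)/w\ge2/(4w)$. Part (a) with $r=4w$ then gives $\mu\ge1/(4w)$ on $[x-4w,x-w]$. Therefore
$$
\sigma\ge\tfrac12\sigma(x)\ \text{ on }[x-w,x],\qquad \sigma\le\tfrac12e^{-1/4}\sigma(x)\ \text{ on }[x-4w,x-2w].
$$
It follows that
$$Q_{-w}(x)-Q_{-4w}(x)\ge\tfrac12(1-e^{-1/4})\sigma(x).$$
Lemma 2.2 now gives $E(x)\ge c\,\sigma(x)^2$. ∎

Inequality (4.1) alone would allow $\sigma$ to vary exponentially across $I_t$. Part (d) shows that such a profile makes $E$ large. We feed this back into (3.5).

**Lemma 4.2.** *For a suitable $\delta=\delta(a)$, there is $K=K(a)$ such that, in the interior of $I_t$,*

$$
-\frac K{d_+}\le\mu\le\frac K{d_-}. \tag{4.2}
$$

*Proof.* By reflection, it suffices to prove the upper bound. Write $d=d_-$. Along an interior trajectory, consider
$$
B=W\sigma\Big(\mu-\frac8d\Big)_+^2=\frac W\sigma\Big(\sigma'-\frac{8\sigma}d\Big)_+^2 .
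$$
This is a $C^1$ function of time, and $B|_{t=t_0}\le h_0$.

Suppose $B>0$ at some time. Then $8/d<\mu$, so Lemma 4.1(d) applies. It gives
$$
0\le D_td=a\int_{x-d}^x\sigma\le a\sigma d,\qquad (\sigma')^2\le C\mu^2E .
$$
The second inequality implies $R\le CS$, with a constant independent of $\delta$. From (2.2)–(2.4) we also have
$$|D_t\sigma|\le C(\sigma^2+E),\qquad |D_t(\sigma')|\le C\big(\sigma|z'|+\sqrt{EF}\big).$$
Differentiating the second formula for $B$ yields
$$
|D_tB|\le CW\Big[\mu^2(\sigma^2+E)+\mu\big(\sigma|z'|+\sqrt{EF}\big)\Big]\le CR\le C_2S,
$$
where $C_2\ge1$ depends only on $a$. Where $B=0$, its derivative vanishes. Thus
$$B\le h+C_2\int_{t_0}^tS\,dt.$$

Insert this into (3.5) and divide by $W\sigma$:
$$
\mu'\le\delta\mu^2-\frac1{20C_2}\Big(\mu-\frac8d\Big)_+^2+Cg .
$$
Now fix $\delta=1/(160C_2)$. Then
$$
\mu'\le-\delta\mu^2+Cg\qquad\text{wherever }\mu\ge16/d .
$$
By (3.3), we may assume that $\int_{I_t}Cg\le1$.

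At the fixed time $t$, set $\nu(x)=\mu(x)-\int_{x-d(x)}^xCg$. On the open set where $\nu>1/(\delta d)$, we have $\mu\ge\nu>16/d$, and hence $\nu'\le-\delta\nu^2$. Thus $1/\nu-\delta d$ is negative and nondecreasing on each component of this set.

Since $\nu$ is bounded, the left endpoint of such a component is an interior point of $I_t$. At that point $1/\nu-\delta d=0$, which is a contradiction. So the set is empty, and
$$\mu\le\frac1{\delta d}+1\le\frac Kd,\qquad K=\delta^{-1}+2\pi.$$
This proves the lemma. ∎

The parameters $\delta$ and $\varepsilon$ are now fixed in terms of $a$. All further constants depend only on $a$.

**Lemma 4.3.** *For every $x\in I_t$,*
$$
\max_{I_t}\sigma\le C\big(\sigma(x)+\sqrt{E(x)}\big)\sqrt{\log\big(e+|\mu(x)|\,|I_t|\big)} .
$$

*Proof.* By reflection, it suffices to bound $\sigma(x+r)$ for $r>0$ with $x+r\in I_t$. By (4.2), $\mu(x+v)\le K/v$ for $0<v<r$. Hence $\sigma(x+r)\le2^K\sigma(x+v)$ for $r/2\le v\le r$. Averaging gives
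$$\sigma(x+r)\le2^KQ_r(x).$$
Let $r_1=r/(1+r|\mu(x)|)$. By Lemma 4.1(c), $Q_{r_1}(x)\le e^2\sigma(x)$. Lemma 2.2, applied to $r$ and $r_1$, completes the proof. ∎

## 5. Proof of the distortion bound

Define
$$
\gamma=\Big(\frac{VY}\sigma\Big)^{1/2}.
$$
We first bound $\gamma$ on average. We then show that its value on a single trajectory controls the stretching of the whole interval.

**Lemma 5.1.** *Let $d=\min(d_-,d_+)$ and $\rho=\log(e|I_t|/d)$. Then*
$$
\int_I\Big(\gamma+\frac Jd\Big)\frac{dy}{\rho^2}\le C .
$$

*Proof.* By (3.4) and (3.5),
$$
\frac{\gamma^2}{J^2}=\frac Y{W\sigma}\le20\mu^2-\frac{20}\delta\mu'+Cg .
$$
For $k\ge1$, let $U$ be the part of the left or right half of $I_t$ on which
$$2^{-k-1}|I_t|\le d\le2^{-k}|I_t|.$$
By (4.2), $|\mu|\le K/|U|$ on $U$. Integrating the inequality above over $U$, and using (3.3) and $|U|\le2\pi$, gives
$$\int_U\frac{\gamma^2}{J^{2}}\,dx\le \frac C{|U|}.$$
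By the Cauchy–Schwarz inequality,
$$\int_U\Big(\frac\gamma J+\frac1d\Big)\,dx\le C.$$
On $U$ we have $\rho\ge1+k\log2$. Sum over $k$ and both halves, and use $dx=J\,dy$. ∎

**Lemma 5.2.** *For every $y\in I$,*
$$
\max_IJ(\cdot,t_1)\le J(y,t_1)\exp\Big(C\log^2\big(e+|I|\gamma(y,t_1)\big)\Big).
$$

*Proof.* Unless stated otherwise, all quantities are evaluated on the trajectory of $y$. We have
$$\frac{D_tY}{Y}\ge \frac{W(\sigma')^2}{Y}=\frac1\sigma\Big(\frac{J\sigma'}\gamma\Big)^2.$$
Together with (3.1), this gives
$$
2\,\frac{D_t\gamma}\gamma\ge\frac\sigma4+\frac E\sigma+\frac1\sigma\Big(\frac{J\sigma'}\gamma\Big)^2 .
$$
Apply the inequality $\sigma/12+b^2/\sigma\ge|b|/\sqrt3$ twice. We obtain

$$
D_t\gamma\ge\frac1{24}\Big[\big(\sigma+\sqrt E\big)\gamma+J|\sigma'|\Big]. \tag{5.1}
$$

Set
$$
\Gamma(t)=|I|\,\gamma(y,t),\qquad M(t)=\frac{\max_IJ(\cdot,t)}{J(y,t)}\ge1 .
$$
The function $\Gamma$ is positive and increasing, $M(t_0)=1$, and $|I_t|\le|I|MJ$. Lemma 3.2 gives $J^2\mu^2=VA/\sigma\le C\gamma^2$. Hence

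$$
|\mu|\,|I_t|\le C_3\Gamma M. \tag{5.2}
$$

The function $\log M$ is Lipschitz. Since $D_t\log J=a\sigma$, for almost every $t$,

$$
\frac d{dt}\log M\le a\Big(\max_{I_t}\sigma-\sigma\Big). \tag{5.3}
$$

Choose $\Gamma_*=\Gamma_*(a)>0$ such that $2C_3\Gamma_*<1$ and $480a\Gamma_*\le\frac12$. Let $t_*$ be the first time in $[t_0,t_1]$ at which $\Gamma\ge\Gamma_*$. If there is no such time, set $t_*=t_1$.

**Before $t_*$.** As long as $M\le2$, (5.2) allows us to use Lemma 4.1(c) in (5.3). With (5.1), this gives
$$
\frac d{dt}\log M\le10a\big(|\sigma'|+\eta\big)|I_t|\le480a\,\frac{d\Gamma}{dt}+\frac1{10}.
$$
Since $t_1-t_0\le1$, it follows that $\log M\le\frac12+\frac1{10}<\log2$. By continuity, $M\le2$ on $[t_0,t_*]$. If $t_*=t_1$, the lemma is proved.

**After $t_*$.** Put $L=\log(e+C_3\Gamma(t_1))$. By Lemma 4.3 and (5.1)–(5.3),
$$
\frac d{dt}\log M\le C\big(\sigma+\sqrt E\big)\sqrt{L+\log M}\le C\sqrt{L+\log M}\ \frac d{dt}\log\Gamma .
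$$
Integrating from $t_*$ to $t_1$ gives
$$
\sqrt{L+\log M(t_1)}\le\sqrt{L+\log2}+C\log\frac{\Gamma(t_1)}{\Gamma_*}\le C\log\big(e+\Gamma(t_1)\big).
$$
Squaring proves the lemma. ∎

*Proof of Proposition 3.1.* Work at time $t_1$. By Lemma 5.1, there is an interior label $y$ at which
$$
|I|\gamma\le C\rho^2,\qquad |I|J\le Cd\rho^2 .
$$
Apply Lemma 5.2 to this label:

$$
|I_{t_1}|\le|I|\max_IJ\le Cd\rho^2\exp\big(C\log^2(e+C\rho^2)\big). \tag{5.4}
$$

Since $|I_{t_1}|/d=e^{\rho-1}$, taking logarithms gives
$$\rho\le C+2\log\rho+C\log^2(e+C\rho^2).$$
Thus $\rho\le C$. The second inequality in (5.4) now gives
$$|I|\max_IJ\le Cd\le C|I_{t_1}|,$$
as required. ∎

## 6. Proof of the main results

*Proof of Theorem 1.* Suppose that $T<\infty$. We show that every trajectory has a neighbourhood of trajectories on which $\omega$ is uniformly bounded on $[0,T)$. Compactness of $\mathbb T$ then contradicts (2.1).

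We begin with an observation about a single trajectory.

> **(S)** Suppose that $\Sigma\ge1+|m|$, that $0<T-t'\le1/(32\Sigma)$, and that $\sigma(t')\le8\Sigma$. Then $|\omega(t)|\le2|\omega(t')|$ for $t'\le t<T$.

Indeed, (2.2) gives $D_t\sigma\le129\Sigma^2$ while $8\Sigma\le\sigma\le16\Sigma$. Hence $\sigma$ cannot reach $16\Sigma$ before time $T$. Since $D_t\omega=\sigma\omega$, the quantity $|\omega|$ grows by at most the factor $e^{1/2}<2$.

Now fix a trajectory, and let $\sigma_*(t)$ be the strain along it.

**Case 1: $\liminf_{t\uparrow T}\sigma_*(t)<\infty$.** Choose $\Sigma\ge1+|m|$ larger than this lower limit. Then choose $t'$ with $T-t'\le1/(32\Sigma)$ and $\sigma_*(t')<8\Sigma$. By continuity, (S) applies to all nearby trajectories. On them,
$$|\omega|\le2\sup_{t\le t'}\|\omega(t)\|_\infty.$$

**Case 2: $\sigma_*(t)\to+\infty$.** We first show that $\omega$ vanishes on this trajectory. Otherwise it is never zero there, and (2.2) gives
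$$
D_t\,\frac{|z|^2+m^2}{|\omega|}=-\frac{2a\sigma E}{|\omega|}\le0
$$
for $t$ near $T$. Then $|z|\le|z|^2/|\omega|$ is bounded, which contradicts $\sigma_*\to\infty$.

By (2.4), we therefore have $D_t(\omega')=(1-a)\sigma\omega'$ on this trajectory. Since $a\ge1$, the quantity $|\omega'|$ is nonincreasing near $T$. Choose $N\ge1$ such that $|\omega'|\le N-1$ along the whole trajectory. Set
$$
\Omega=2\pi C_\sharp N,\qquad \Sigma=\frac{\Omega+1+|m|+N^2}\varepsilon .
$$
Choose $t_0<T$ such that
$$T-t_0\le\frac1{32\Sigma},\qquad \sigma_*\ge8\Sigma\ \text{ on }[t_0,T).$$

Label trajectories by their positions at time $t_0$, and let $y_0$ be the label of the chosen one. There is an open interval $U\ni y_0$ on which, at time $t_0$,
$$
|\omega'|\le N,\qquad|\omega|\le1,\qquad\sigma>\Sigma,\qquad\int_Uh_0\,dy\le\varepsilon .
$$
We claim that $|\omega|\le2\Omega$ on $U\times[t_0,T)$.

Take $b\in U\setminus\{y_0\}$, and let $I$ be the closed interval with endpoints $y_0$ and $b$. Let $t_1$ be the supremum of the times $t<T$ for which
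$$
\sigma>\Sigma\quad\text{and}\quad|\omega|<\Omega+1\qquad\text{on }I\times[t_0,t].
$$
For $t_0\le t<t_1$, the interval $I$ is admissible on $[t_0,t]$, by the choice of $\Sigma$. On $I$ we have $|\omega(y,t_0)|\le N|I|$, and $V\le V^a=J$. Proposition 3.1 therefore gives

$$
\max_{I_t}|\omega|\le N|I|\max_IJ\le C_\sharp N|I_t|\le\Omega. \tag{6.1}
$$

If $t_1=T$, this proves the claim for $b$.

If $t_1<T$, then admissibility and (6.1) hold at time $t_1$ by continuity. The condition $|\omega|<\Omega+1$ has not failed, so $\sigma=\Sigma$ at some point of $I_{t_1}$. By Lemma 4.1(b), one endpoint of $I_{t_1}$ has
$$\sigma\le e^2\Sigma<8\Sigma.$$
Since $\sigma_*\ge8\Sigma$, this endpoint is $X(b,t_1)$. By (S) and (6.1), $|\omega|\le2\Omega$ on the trajectory of $b$ up to time $T$. This proves the claim.

The solution is bounded on $[0,t_0]$, so Case 2 is complete. We have contradicted (2.1), and hence $T=\infty$. ∎

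The last inequality in (6.1) uses the finite length of the circle. This agrees with the blow-up results on the line [CHH, HQS2], where the solutions expand to infinite length.

*Proof of Corollary 2.* For $a\ge1$, apply Theorem 1. For $0<a<1$, the solution with $\omega_0=-\sin x$ blows up by [HQS1, Theorem 1.1].

For $a\le0$, blow-up goes back to [CLM, CC], and the periodic case follows directly from (2.2). The solution with $\omega_0=-\sin x$ is odd, so $m=0$ and $u=\omega=0$ at the origin. Thus
$$\frac d{dt}\sigma(0,t)\ge\tfrac12\sigma(0,t)^2,\qquad \sigma(0,0)=1,$$
which forces $T\le2$. ∎
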